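\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\ev}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\val}{val}

\title{Central Extensions of Relatively Hyperbolic Groups\\
and an Automatic Group that is not Biautomatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Neumann and Reeves \cite{NR2} proved that every virtually central extension of a word hyperbolic group by a finitely generated abelian group is biautomatic. This strengthened an unpublished claim of Thurston that the central extensions are automatic. We determine exactly when the same conclusion holds over a relatively hyperbolic group: the extension is biautomatic if and only if its restrictions to the peripheral subgroups are (Theorem \ref{main}).

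We then show that over a general biautomatic group the step from automatic to biautomatic cannot be made. There is a compact nonpositively curved square complex whose fundamental group has a central extension by $\Z$ that is automatic and not biautomatic (Theorem \ref{auto}). This gives a negative answer to the question whether every automatic group is biautomatic \cite[\S2.5]{ECHLPT}.

The closest earlier work on the first result is Rebbechi's thesis \cite{R}. He proved biautomaticity for central extensions of geometrically finite groups of isometries of hyperbolic space which split over the parabolic subgroups. He also proved that a relatively hyperbolic group is itself biautomatic if its peripheral subgroup has a prefix-closed biautomatic structure (see also \cite{AC}). He conjectured that a central extension of such a group is biautomatic if it splits over the peripheral subgroup. Theorem \ref{main} contains this conjecture, and it needs no splitting. Like Rebbechi, we start from the maximising technique of \cite{NR2}, which is attributed there to ideas of Epstein and Fujiwara. We maximise only over paths that use no peripheral coset twice, and we use the same maximisation to produce a clock that synchronises the normal forms.

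The counterexample rests on a different idea. An automatic structure may change, as it reads a word, the way in which it lifts a free subgroup to the extension. A biautomatic structure must provide one quasimorphism that serves for all conjugates of that subgroup, and an averaging argument shows that there is none.

Finally we consider boundedness, the other property of extensions of word hyperbolic groups established in \cite{NR2}. Central extensions given by bounded cocycles preserve bicombability \cite{Ge} and hierarchical hyperbolicity \cite{FMS}. We show that they do not preserve biautomaticity (Theorem \ref{bdd}).

\section{Preliminaries}

We follow the terminology of \cite{ECHLPT} and \cite{NR2}. A word $w$ on a finite subset of a finitely generated group has a value $\ev w$. It defines a path $w(t)$ which starts at $1$, visits the values of the initial segments of $w$, and then rests at $\ev w$. Its translate by $g$ is written $gw$. Two paths \emph{synchronously $\delta$-fellow-travel} if they are within $\delta$ of each other at all times. They do so \emph{asynchronously} if this holds after non-decreasing reparametrisations.

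A regular language $L$ that evaluates onto the group is an \emph{automatic structure} if words $w,w'\in L$ whose values are at distance at most $1$ synchronously fellow-travel, with a uniform constant. It is \emph{biautomatic} if the same holds for $xw$ and $w'$ whenever $x$ is a generator and $x\ev w=\ev{w'}$. A subset is \emph{$L$-rational} if the words of $L$ with values in it form a regular language. We use three facts about a biautomatic structure $L$ from \cite{GS}. A subgroup is $L$-rational if and only if the paths of $L$ that end in it stay a bounded distance from it. Such a subgroup is biautomatic. The centraliser of a finite set is $L$-rational.

Let $G$ be finitely generated, let $A$ be finitely generated abelian, and let
$$0\to A\xrightarrow{\iota}E\xrightarrow{\pi}G\to1$$
be \emph{virtually central}, meaning that $G$ acts on $A$ through a finite group. For $e,e'$ in one fibre, define $e-e'\in A$ by $e=\iota(e-e')e'$. A section $s\colon G\to E$ has cocycle $\sigma(g,h)=s(g)s(h)-s(gh)$. The cocycle is \emph{bounded} if it takes finitely many values, and \emph{weakly bounded} if $\sigma(g,G)$ and $\sigma(G,g)$ are finite for every $g$.

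\begin{definition}
A section $s$ is \emph{regular} if some regular language $L$ on a finite subset of $E$ evaluates bijectively onto $s(G)$ and has the following property. For all $e,e'\in E$ there is a $\delta$ such that $ew$ and $w'$ synchronously $\delta$-fellow-travel in $E$ whenever $w,w'\in L$ and $\pi(e\ev we')=\pi(\ev{w'})$.
\end{definition}

It is enough that $L$ evaluate onto $s(G)$, since one can then pass to shortlex least representatives. We need the following results of Neumann and Reeves. The ``only if'' in the first part depends on work of Mosher \cite{M}.

\begin{theorem}[{\cite[Theorem A and 2.2--2.4]{NR1}}]\label{NR}\leavevmode
\begin{enumerate}
\item $E$ is biautomatic if and only if it has a regular section. For such a section, $L$ projects to a biautomatic structure on $G$, the cocycle is weakly bounded, and each set $\{g:\sigma(g,h)=a\}$ is $L$-rational. Moreover $LL_A$ is a biautomatic structure on $E$ for a suitable language $L_A$ on $A$.
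\item Let $A\to B$ be an equivariant homomorphism of finitely generated abelian groups with finite $G$-actions. If $E$ is biautomatic, so is its pushout along $A\to B$. The converse holds if the kernel and cokernel are finite.\qed
\end{enumerate}
\end{theorem}

Here is the first main theorem. Word hyperbolic groups are the case $k=0$.

\begin{theorem}\label{main}
Let $G$ be finitely generated and hyperbolic relative to $P_1,\dots,P_k$, and let $E$ be a virtually central extension of $G$ by a finitely generated abelian group. Then $E$ is biautomatic if and only if each $E_i=\pi^{-1}(P_i)$ is biautomatic.
\end{theorem}

Over a biautomatic group a splitting is a regular section. Applying Theorem \ref{NR}(2) to multiplication by an integer, we obtain the following, which includes Rebbechi's conjecture.

\begin{corollary}
If each $P_i$ is biautomatic and the class of $E$ has finite order in each $H^2(P_i;A)$, then $E$ is biautomatic.\qed
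\end{corollary}

We finish this section with the easy direction of Theorem \ref{main} and a reduction of the other. Suppose $E$ is biautomatic and give it the structure $LL_A$. The projections of its paths trace uniform quasigeodesics in $G$ \cite[Theorem 3.3.4]{ECHLPT}. Such quasigeodesics with both ends in $P_i$ stay a bounded distance from $P_i$ \cite[Lemma 4.15]{DS}. So $E_i$ is rational, and hence biautomatic.

For the converse, let $Q$ be the image of $G$ in $\operatorname{Aut}(A)$, and map a finitely generated free $\Z Q$-module $B$ onto $A$. This map splits rationally. Hence there is an equivariant map $A\to B$ such that $A\to B\to A$ is multiplication by a non-zero integer. By Theorem \ref{NR}(2), the hypothesis on the $E_i$ passes to the pushout along $A\to B$, and biautomaticity of that pushout passes back to $E$. So we may assume that $A=\Z^r$ and that $G$ acts by permuting the coordinates.

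\section{Extensions with Biautomatic Peripheral Subgroups are Biautomatic}

Assume that $A$ is as just described and that each $E_i$ has a regular section, with language $L_i$. We shall construct a regular section for $E$. Write $w_p$ for the word of $L_i$ over $p\in P_i$. After changing one word we may assume that $w_1$ is empty.

Put $\wh E=E\times\Z^2$ and $\wh A=A\times\Z^2$, and call the two new coordinates the \emph{clock} and the \emph{length}. Give every letter of every $L_i$ clock coordinate $-1$ and length coordinate $0$, and let $s(p)\in\wh E$ be the value of $w_p$. For fixed $a,b\in P_i$ the difference
\begin{equation}\label{diff}
s(apb)-s(a)s(p)s(b)
\end{equation}
takes finitely many values, and the words $w_p$ that give any one value form a regular language. Indeed, the pairs $(w_p,w_{apb})$ are recognised by a synchronous two-tape automaton that follows their word difference in $E$. Since each word determines the other, pumping bounds the difference of their lengths. In particular $s$ has a weakly bounded cocycle on each $P_i$.

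Let $X$ be a finite generating set for $G$, closed under formal inverses and containing the projections of the letters of the $L_i$. It gives a length $|g|$ and a metric $d$. Until the construction of the final language, words are in the alphabet
$$X\sqcup(P_1\smallsetminus1)\sqcup\dots\sqcup(P_k\smallsetminus1),$$
and have values in $G$. This alphabet gives a metric $\hat d\le d$, to which ``geodesic'' will refer. An edge that starts at $g$ and has label in $P_i\smallsetminus1$ \emph{lies in} the coset $gP_i$. Cosets of different $P_i$ are regarded as different, and edges labelled from $X$ lie in no coset.

A word is \emph{admissible} if no two of its edges lie in the same coset. It is \emph{taut} if it is admissible and each subword $v$ has $\len v\le2\hat d(1,\ev v)+4$. Geodesic words are taut. We use the following two properties of relatively hyperbolic groups. The first is the definition in \cite{O}, and the second is \cite[Theorem 3.23]{O}.
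\begin{itemize}
\item[(H1)] There is a finite set of relators such that any word of length $n$ with value $1$ is, in the free product $F(X)*P_1*\dots*P_k$, a product of $O(n)$ conjugates of relators and their inverses.
\item[(H2)] For each $m$ there is an $R=R(m)\ge m$ with the following property. Take two taut paths whose initial points, and whose terminal points, are within $d$-distance $m$. Each vertex of one is within $d$-distance $R$ of a vertex of the other. If one has an edge in a coset $Y$ whose label has $|p|>R$, then the other has an edge in $Y$. If both have edges in $Y$, then the corresponding ends of these edges are within $d$-distance $R$.
\end{itemize}

Choose lifts $\wt x\in E\times0$ of the letters of $X$, compatibly with inversion. Put $\wt p=s(p)$ for the other letters, and let $\wt w$ be the product of the lifts of the letters of $w$.

\begin{lemma}\label{area}
There is an integer $K\ge1$ with these properties.
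\begin{enumerate}
\item If a closed path of length $n$ has exactly one edge in some coset, then the label $p$ of that edge has $|p|\le Kn$.
\item If $w,w'$ are admissible and $\ev w=\ev{w'}$, then each coordinate of $\wt w-\wt{w'}$ has absolute value at most $K(\len w+\len w')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying (H1) to a closed path of length $n$ gives $O(n)$ relator loops. For a coset $Y$, let $\Delta_Y$ be the graph on $Y$ formed by the edges of these loops that lie in $Y$, and let $n_Y$ be their number. Then $\sum n_Y=O(n)$, and the labels belong to a fixed finite symmetric set $\Omega$. The sum of the boundaries of the edges of a path that lie in $Y$ is unchanged by the relations of the free product. For our closed path it therefore has coefficient sum zero on each component of $\Delta_Y$. Part 1 follows.

For part 2 use the closed path $ww'^{-1}$. Choose a base point $y$ in each coset $Y$. It is to be the initial point of the edge of $w$ in $Y$ if there is one, and otherwise that of $w'$ if there is one. Choose $e\in\wh E$ over $y$ and put $\tau_Y(yp)=es(p)$. Transport fibres along an edge labelled $x\in X$ by right multiplication by $\wt x$, and along an edge from $g$ to $g'$ in $Y$ by
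$$\iota(\alpha)\tau_Y(g)\mapsto\iota(\alpha)\tau_Y(g').$$
This transport respects the relations of the free product and commutes with left multiplication by $\wh A$.

Along the edge from $ya$ to $yap$, transport differs from right multiplication by $s(p)$ by the amount $s(a)s(p)-s(ap)$, up to a permutation of coordinates. By weak boundedness and the cocycle relation, this is $O(m)$ if either $a$ or $p$ is a product of $m$ elements of $\Omega\cap P_i$. So every relator loop has bounded holonomy, and $ww'^{-1}$ has holonomy $O(n)$.

Transport along $w$ is exactly right multiplication by $\wt w$. For $w'$ a discrepancy arises only in a coset $Y$ used by both paths. Say the edge of $w'$ runs from $ya$ to $yap$. By the first paragraph, the component of $ya$ in $\Delta_Y$ contains $y$ or $yap$. So the discrepancy is $O(n_Y)$, and we sum over $Y$.
\end{proof}

Put $C=3K$, let $\zeta$ be the central element $\iota(-C,\dots,-C)$ of $\wh E$, and put $\val(w)=\wt w\zeta^{\len w}$. Order each fibre of $\wh E$ coordinatewise. Left and right multiplication preserve these partial orders. Define
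$$\rho(g)=\sup\{\val(w):w\text{ is admissible and }\ev w=g\}.$$
By Lemma \ref{area}(2) the supremum is attained in each coordinate separately. A word that attains it in some coordinate is called \emph{maximising} for that coordinate.

\begin{lemma}\label{max}
Maximising words are taut, $\rho(1)=1$, and the cocycle of $\rho$ is weakly bounded.
\end{lemma}

\begin{proof}
Let $w=uvu'$ be maximising, and replace $v$ by a geodesic $\gamma$ with the same ends. We make the result admissible as follows. If some edge of $\gamma$ shares a coset with an edge of $u$, take the last such edge of $\gamma$. Replace the two edges and everything between them by at most one edge in that coset. Then do the same with the first remaining edge of $\gamma$, if any, that shares a coset with an edge of $u'$.

The new word is admissible. It comes from $w$ by replacing a subword $v_1$ containing $v$ by a word $v_2$ with $\len v_2\le\len\gamma$. Maximality and Lemma \ref{area} give
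$$C(\len v_1-\len v_2)\le K(\len v_1+\len v_2).$$
Hence $\len v\le2\len\gamma$, which proves the first two claims.

If $w$ is admissible and $x\in X$, then $wx$ and $xw$ are admissible. So $\rho(gx)\ge\rho(g)\wt x\zeta$ and $\rho(xg)\ge\wt x\rho(g)\zeta$. These inequalities and their counterparts for $x^{-1}$ give weak boundedness.
\end{proof}

An initial segment of a maximising word may fail to be maximising, but only by a bounded amount.

\begin{lemma}\label{prefix}
If $uv$ is maximising for some coordinate, then that coordinate of $\rho(\ev u)-\val(u)$ is uniformly bounded.
\end{lemma}

\begin{proof}
Let $u'$ be maximising for the same coordinate, with value $\ev u$, and put $R=R(0)$. Suppose that in the path $u'v$ an edge of $u'$ shares a coset with an edge of $v$. Then $u$ has no edge in this coset, so by (H2) the label $p$ of the edge of $u'$ has $|p|\le R$. Also the edge of $v$ starts within $\hat d$-distance $R+1$ of $u$. As $uv$ is taut, it is among the first $2R+7$ edges of $v$.

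Replace these boundedly many edges of $u'$ by shortest words in $X$, obtaining $u''$. Then $\val(u'')-\val(u')$ is bounded and $u''v$ is admissible. By maximality, $\val(u'')\le\val(u)$ in the given coordinate.
\end{proof}

For a word $\gamma=y_1\dots y_n$ we write $\gamma_j=y_1\dots y_j$ and $g_j=\ev{\gamma_j}$.

\begin{lemma}\label{shadow}
There is an $N$ with the following property. If $\gamma=y_1\dots y_n$, with $n\ge1$, and $w$ are taut words with the same value, then $w=v_1\dots v_n$, where $\len v_j\le N$ and $\ev{v_1\dots v_j}=g_jh_j$ with $|h_j|\le N$, and for each $j$ one of the following holds.
\begin{itemize}
\item[(a)] $y_j$ and all letters of $v_j$ lie in the $d$-ball of radius $N$.
\item[(b)] $y_j$ is a letter from some $P_i$ and $v_j=v'(ay_jb)v''$ with $a,b\in P_i$. The edge labelled $ay_jb$ runs from $g_{j-1}a^{-1}$ to $g_jb$, and $a$, $b$ and the letters of $v',v''$ lie in that ball.
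\end{itemize}
\end{lemma}

\begin{proof}
Put $R=R(0)$ and $R'=R(R)$, and assume $R\ge1$. Call $y_j$ \emph{long} if $|y_j|>R'$. Each long edge has a partner in $w$, which lies in the same coset and has ends within $R$ of its own. Partners occur in the same order as the long edges. To see this, apply (H2) to the initial segments that stop just before a long edge and just before its partner.

Deleting the long edges and their partners leaves pairs of subpaths whose corresponding ends are within $R$. By (H2) their letters satisfy $|y|\le R'+2R$, so they are uniform quasigeodesics for $d$. In each pair, choose for each $g_j$ a time $t_j$ with $d(g_j,w(t_j))\le R'$, matching ends to ends. Consecutive $t_j$ differ by a bounded amount, and a bound on $|t_j-t_l|$ gives a bound on $|j-l|$. It follows that $\max_{l\le j}t_l$ differs from $t_j$ by a bounded amount. Cut $w$ at these maxima to get pieces of type (a).

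A subpath of $w$ paired with an empty subpath of $\gamma$ has bounded length, and we attach it to a neighbouring partner edge. The partner edges then give pieces of type (b).
\end{proof}

By a \emph{shadow} of $\gamma$ we mean any admissible word with such a decomposition. We do not require that it be taut or that $h_n=1$.

Admissibility can be tested locally here. Suppose $\gamma$ is taut, $w$ has such a decomposition, and $w$ is not admissible. Take two edges in one coset, as close together along $w$ as possible, and let $u$ be the word between them. If they belong to $v_j$ and $v_l$ then $\hat d(g_j,g_l)\le4N+1$, so $|j-l|$ and $\len u$ are bounded. The word $u$ is admissible and has no edge in that coset. Closing it up by at most one edge, we see from Lemma \ref{area}(1) that its letters are bounded too. Thus there is a finite set $U$ of words such that $w$ is admissible exactly when it has no \emph{forbidden} subword $pup'$, with $p,p'$ letters from one $P_i$, $u\in U$ and $\ev u\in P_i$.

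Choose $N'>2N+1$ so that $N'-2N$ exceeds $|y|$ for every letter $y$ occurring in $U$. The \emph{type} of a letter $y$ is $y$ itself if $|y|\le N'$. Otherwise it consists of the index $i$ of the subgroup that $y$ comes from, the action of $y$ on $\wh A$, and the values of (\ref{diff}) at $p=y$ for all $|a|,|b|\le N$. There are finitely many types, and the words $w_p$ with $p$ of a given type form a regular language.

\begin{proposition}\label{det}
There is a deterministic finite automaton which reads the types of the letters of any taut word $y_1\dots y_n$ and, at step $j$, outputs the element $\beta_j\in\wh A$ for which
$$\rho(g_j)=\rho(g_{j-1})\,\wt{y_j}\,\iota(\beta_j).$$
In particular the $\beta_j$ lie in a finite set.
\end{proposition}

\begin{proof}
We first build a nondeterministic automaton whose runs are the shadows of $\gamma=y_1\dots y_n$. Its state after $j$ letters records $h_j$, the action of $g_j$ on $\wh A$, and enough of the last letters of the shadow to detect forbidden subwords. A peripheral letter that does not occur in $U$ is recorded only by its index $i$.

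A transition of kind (a) is a choice of $v_j$ with $h_{j-1}\ev{v_j}=y_jh_j$. A transition of kind (b) is a choice of $v',a,b,v''$ with $h_{j-1}\ev{v'}a=1$, $b\ev{v''}=h_j$ and $ay_jb\ne1$. Transitions that create forbidden subwords are excluded. All of this depends on $y_j$ only through its type.

Put $\alpha_j=\val(v_1\dots v_j)-\wt{\gamma_j}\rho(h_j)$. Then
$$\alpha_j-\alpha_{j-1}=g_{j-1}\cdot\bigl(\rho(h_{j-1})\val(v_j)-\wt{y_j}\rho(h_j)\bigr).$$
This is determined by the state, the type and the transition. In case (b) this is because $\rho(h_{j-1})\wt{v'}s(a)$ and $s(b)\wt{v''}\rho(h_j)^{-1}$ are known elements of $\wh A$, while the type supplies (\ref{diff}) and the action of $y_j$.

Fix a coordinate. Call that coordinate of $\alpha_j$ the \emph{weight} of the run at time $j$, and let $f_j$ be that coordinate of $\rho(g_j)-\wt{\gamma_j}$. Since shadows are admissible and $\rho$ has a weakly bounded cocycle, all weights at time $j$ are at most $f_j+D$ for a constant $D$. By Lemmas \ref{max} and \ref{shadow}, $f_n$ is the largest final weight of a run with $h_n=1$. After enlarging $D$, Lemma \ref{prefix} shows that a run attaining it has weight at least $f_j-D$ at every time $j$.

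We now use a subset construction as in \cite{NR2}. For each state, record how far the best surviving run to that state lags behind the best surviving run of all. At each step extend the surviving runs, and discard those that lag by more than $2D$. This takes finite memory, and it yields the increments of the best weight.

By induction on $j$, some surviving run is in the same state as the optimal run above and has at least its weight. So $f_n$ is the best weight minus the least lag among states with $h_n=1$. Initial segments of taut words are taut, so the automaton knows $f_j-f_{j-1}$ at every step. Do this for all coordinates at once and apply the action of $g_j^{-1}$ to obtain $\beta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The length coordinate of $\rho(g)$ is $-C\hat d(1,g)$. Let $\gamma$ be geodesic and let $y$ be a letter. If $y$ and the last letter of $\gamma$ come from the same $P_i$, then $\gamma y$ is not geodesic. Otherwise $\gamma y$ is taut, and it is geodesic exactly when the last output has length coordinate $-C$. So a finite automaton recognises geodesic words from their types.

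For $x\in X$ let $w_x$ be the one-letter word $\wt x$. The words
$$w_{y_1}\iota(\beta_1)\,w_{y_2}\iota(\beta_2)\cdots w_{y_n}\iota(\beta_n),\qquad y_1\dots y_n\text{ geodesic},$$
thus form a regular language $\Lambda$ on a finite subset of $\wh E$, and $\Lambda$ evaluates onto $\rho(G)$.

The \emph{spelling} of any word $y_1\dots y_n$ is the projection to $G$ of the path $w_{y_1}\dots w_{y_n}$. Its \emph{cost} is $Cn$ plus the sum of $\len w_p$ over its peripheral letters $p$. The clock coordinate of $\rho(g)$ is $-T(g)$, where $T(g)$ is the least cost of an admissible word for $g$. By Lemma \ref{max}, $T$ changes by a bounded amount under left or right multiplication by a generator. We make three observations.

(i) \emph{Each point $e$ of a path of $\Lambda$ is a bounded distance from $\rho(\pi(e))$.} An initial segment of $w_p$ can be completed to some $w_{p'}$ by boundedly many letters, since $L_i$ is regular. If $p=y_j$ and the segment is not empty, then $\gamma_{j-1}p'$ is taut, and we apply Proposition \ref{det} to it.

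(ii) \emph{The spellings of taut words with the same value asynchronously fellow-travel.} This follows from Lemma \ref{shadow} and the fellow-traveller property of the $L_i$. If $\gamma$ is geodesic and $x\in X$, then $x\gamma$ and $\gamma x$ are taut. So the projection of $\Lambda$ has the asynchronous fellow-traveller property on both sides.

(iii) \emph{If $g$ precedes $g'$ on the projection of a path of $\Lambda$, then}
$$d(g,g')\le T(g')-T(g)+O(1).$$
By completing as in (i), we may move $g'$ a bounded distance so that it is the value of a taut word whose spelling passes through $g$. Take an admissible word for $g'$ of cost $T(g')$. By (ii) its spelling passes through a point $g''$ near $g$. Cut it there and complete the last peripheral letter. The result is an admissible word with value near $g$ and cost at most $T(g')-d(g'',g')+O(1)$, as required.

It remains to synchronise. For $w\in\Lambda$ and $m\ge0$, let $t_m$ be the first time, if any, at which the clock coordinate of $w(t)$ is at most $-m$. Cut $w$ at these times, and replace each piece, empty or not, by the single letter that is its value. By (i), (iii) and weak boundedness, the values of the pieces and of their initial segments lie in a finite set. So a finite transducer performs this operation, and the resulting language $L$ is regular.

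At the $m$-th cut point we have $T=m+O(1)$, and the number of pieces is $T(\pi(\ev w))+O(1)$. Take two projected paths that fellow-travel as in (ii). Their numbers of pieces differ by a bounded amount. The $m$-th cut point of the first is near a point of the second at which $T=m+O(1)$. By (iii), that point is near the $m$-th cut point of the second, or near its end if there is no such cut point.

Hence the projection of $L$ has the synchronous fellow-traveller property on both sides. By (i) and weak boundedness, the paths fellow-travel in $\wh E$ as well. Forgetting the two extra coordinates, we have a regular section for $E$, and Theorem \ref{NR} applies.
\end{proof}

\section{An Automatic Central Extension that is not Biautomatic}

Fundamental groups of compact nonpositively curved square complexes are biautomatic \cite{NiR}. In this section we prove:

\begin{theorem}\label{auto}
There is a central extension $0\to\Z\to E\to G\to1$, with $G$ the fundamental group of a compact nonpositively curved square complex, such that $E$ is automatic and not biautomatic.
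\end{theorem}

We describe a family of extensions, which will be used again in Section 4. Let $\cC$ be a finite set of \emph{colours}, and let $F$ be free on the letters $x_i$ with $x\in\cC$ and $i\in\FF_3$. For a word $u$ in the colours, $u_i$ denotes the word obtained by giving every letter the subscript $i$.

A \emph{rule} is a quadruple $(u,v,\cD,m)$. Here $u$ is a non-empty positive word in the colours, $v$ is a word of the same length which is positive or the inverse of a positive word, $\cD\subset\cC$, and $m\in\Z$. Given finitely many rules, let $E$ be generated by $F$, a central element $z$, letters $q,q',r_0,r_1,r_2$, and one letter $t$ for each rule, with relations
\begin{gather}
x_iq=qx_i,\qquad x_iq'=q'x_i,\qquad r_jx_i=x_{i+j}r_{i-j}\qquad(x\in\cC,\ i,j\in\FF_3),\label{gauge}\\
t^{-1}u_1t=v_1z^m,\qquad t^{-1}x_0t=x_0\quad(x\in\cD).\label{rule}
\end{gather}
Put $G=E/\langle z\rangle$. The relations involving the $r_j$ are those of a bireversible automaton of lamplighter type. Such automata, and their description by power series used below, appear in \cite{BDR} and \cite{SS}.

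If $u_1=\xi_1\dots\xi_n$ and $v_1=\eta_1\dots\eta_n$, introduce letters $t^{(l)}$ with $t^{(0)}=t^{(n)}=t$. Subdivide the first relation of (\ref{rule}) into the relations $\xi_lt^{(l)}=t^{(l-1)}\eta_l$, with an extra factor $z^m$ on the right when $l=n$. Call the $x_i^{\pm1}$ \emph{vertical} letters, and call the other generators of $G$ and their inverses \emph{horizontal}. Each relation is now a square, which can be read in four ways:
\begin{equation}\label{square}
\xi\tau=\tau'\eta z^k,\quad
\xi^{-1}\tau'=\tau\eta^{-1}z^{-k},\quad
\eta\tau^{-1}=\tau'^{-1}\xi z^{-k},\quad
\eta^{-1}\tau'^{-1}=\tau^{-1}\xi^{-1}z^k.
\end{equation}
Here $\xi,\eta$ are vertical and $\tau,\tau'$ are horizontal.

No two readings have the same left side. For the $r_j$ this is because any two of $i,j,i+j,i-j$ determine the others. For a rule it is because the letters of $u_1$ have a common sign, so do those of $v_1$, and none has subscript $0$. Thus the link in the presentation complex of $G$ is a bipartite graph without double edges, and the complex is nonpositively curved.

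The horizontal generators fall into \emph{families}: $\{q\}$, $\{q'\}$, $\{r_0,r_1,r_2\}$, and the letters $t^{(l)}$ of each rule. Each family is the vertex set of a connected graph with one edge for each of its squares. The two vertical sides of the squares give two immersions of this graph in the rose of $F$. So $E$ is a multiple HNN extension of $F\times\langle z\rangle$ with $z$ of infinite order, and $G$ is a multiple HNN extension of $F$. By Britton's lemma, the centralisers of $q$ and $q'$ in $G$ are $F\times\langle q\rangle$ and $F\times\langle q'\rangle$. Hence the centraliser of $\{q,q'\}$ is $F$.

A real function $\phi$ on a group is a \emph{quasimorphism} of defect at most $D$ if $|\phi(ff')-\phi(f)-\phi(f')|\le D$ for all $f,f'$. It is \emph{homogeneous} if $\phi(f^n)=n\phi(f)$ for all $n\in\Z$.

\begin{lemma}\label{qm}
If $E$ is biautomatic, then $F$ has a homogeneous quasimorphism $\phi$ with the following properties.
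\begin{enumerate}
\item If $f,f'\in F$ and $f$ is conjugate in $E$ to $f'z^k$, then $\phi(f)=\phi(f')+k$.
\item There is an $N\ge1$ such that, for fixed positive letters $\xi_l$ and positive or empty words $f_l$, the value $\phi(f_0\xi_1^{Nn_1}f_1\cdots\xi_k^{Nn_k}f_k)$ is an affine function of the positive integers $n_1,\dots,n_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a regular section $s$, with language $L$ and cocycle $\sigma$. Define $h\colon E\to\Z$ by $e=s(\pi(e))z^{h(e)}$, so that
$$h(ee')=h(e)+h(e')+\sigma(\pi(e),\pi(e')).$$
By weak boundedness, left or right multiplication by a fixed element changes $h$ by a bounded amount.

Suppose $w_1w_2\in L$. As $L$ is regular, there are words $v,v'$ of bounded length with $w_1v\in L$ and $v'w_2\in L$. Since $h$ vanishes on the values of $L$, both $h(\ev{w_1})$ and $h(\ev{w_2})$ are bounded. Hence so is $\sigma(\pi(\ev{w_1}),\pi(\ev{w_2}))$.

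Now let $f_1f_2$ be a reduced product in $F$. Being a centraliser, $F$ is $L$-rational, so the projection of the path of $L$ over $f_1f_2$ stays near $F$. It thus gives a sequence with bounded steps from $1$ to $f_1f_2$ in the Cayley tree of $F$, and this sequence must pass near $f_1$. Cutting the path there and using weak boundedness, we find that $h(f_1f_2)-h(f_1)-h(f_2)$ is uniformly bounded.

The function $\frac12(h(f)-h(f^{-1}))$ has the same property and is odd, so it is a quasimorphism on $F$. Its homogenisation is
$$\phi(f)=\lim_{n\to\infty}\frac{h(f^n)-h(f^{-n})}{2n}.$$
If $f$ is conjugate to $f'z^k$, then $h(f^n)=h(f'^n)+kn+O(1)$ for $n\in\Z$. This gives part 1.

For a vertical letter $\xi$ and an integer $a$, the set $\{f\in F:\sigma(f,\xi)=a\}$ is $L$-rational. Its words stay near $F$, so a finite transducer rewrites them in the basis of $F$. The reduced forms of the words of a regular language again form a regular language \cite{Be}. So one deterministic finite automaton, reading the reduced word $f$, determines all the differences $h(f\xi)-h(f)$.

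Choose $N$ so that each word $\xi^N$ acts idempotently on its states. In a block $\xi^{Nn}$, every copy of $\xi^N$ after the first then starts and ends in the same state and contributes the same amount. So for $f$ as in part 2 and fixed $M\in\Z$, the value $h(f^M)$ is affine in $n_1,\dots,n_k$. The same follows for $\phi(f)$.
\end{proof}

\begin{lemma}\label{average}
If a homogeneous quasimorphism $\phi$ on $F$ satisfies Lemma \ref{qm}(1), then its value on a positive word depends only on the sequence of colours.
\end{lemma}

\begin{proof}
Let $w$ be positive of length $n$, and let $W$ be the set of the $3^n$ positive words with the same colours as $w$. For $J=(j_1,\dots,j_n)\in\FF_3^n$ put $r_J=r_{j_1}\cdots r_{j_n}$. The relations (\ref{gauge}) give
$$r_Jw=w^Jr_{\theta(J)}\qquad\text{with }w^J\in W.$$
The map $\theta$ is a permutation of $\FF_3^n$, since $i$ and $i-j$ determine $j$ and $i+j$.

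We claim that $J\mapsto w^J$ is a bijection onto $W$. Encode the subscripts $i_0,\dots,i_{n-1}$ of a word as $I=\sum i_ly^l$ in $\FF_3[y]/(y^n)$. Moving $r_j$ across the word replaces $I$ by $\lambda I+j/(1+y)$, where $\lambda=(1-y)/(1+y)$. So $w^J$ is encoded by
$$\lambda^nI+\frac{j_1+j_2\lambda+\dots+j_n\lambda^{n-1}}{1+y}.$$
Since $\lambda-1=y/(1+y)$, the elements $1,\lambda,\dots,\lambda^{n-1}$ form a basis of $\FF_3[y]/(y^n)$. The claim follows.

If $M$ is the order of $\theta$, then
$$r_Jw^Mr_J^{-1}=w^Jw^{\theta(J)}\cdots w^{\theta^{M-1}(J)}.$$
With $D$ the defect of $\phi$, this gives
$$\Bigl|\phi(w)-\frac1M\sum_{l=0}^{M-1}\phi\bigl(w^{\theta^l(J)}\bigr)\Bigr|\le D.$$
Averaging over $J$ shows that $\phi(w)$ is within $D$ of the mean of $\phi$ on $W$. So any two positive words with the same colours have values within $2D$ of each other. Applied to their powers, this shows that the values are equal.
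\end{proof}

We may therefore apply $\phi$ to positive words in the colours. Let $(u,v,\cD,m)$ be a rule with $v$ positive, and let $p,p'$ be positive or empty words in $\cD$. Then $t$ conjugates $p_0u_1p'_0$ to $p_0v_1p'_0z^m$, so
\begin{equation}\label{rewrite}
\phi(pup')=\phi(pvp')+m.
\end{equation}

For the rest of this section take $\cC=\{a,b\}$ and the four rules
$$(ab,\,ba,\,\cC,\,0),\qquad(a,\,a^{-1},\,\emptyset,\,1),\qquad(b,\,b^{-1},\,\emptyset,\,1),\qquad(ab,\,(ab)^{-1},\,\emptyset,\,1).$$
We call the last three the \emph{inverting} rules. Theorem \ref{auto} follows from the next two propositions.

\begin{proposition}\label{notbi}
$E$ is not biautomatic.
\end{proposition}

\begin{proof}
Suppose it is, and take $\phi$ from Lemma \ref{qm}. The inverting rules give $\phi(u)=-\phi(u)+1$ for $u=a,b,ab$, so
$$\phi(a)=\phi(b)=\phi(ab)=\tfrac12.$$
By (\ref{rewrite}) and the first rule,
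$$n\phi(ab)=\phi((ab)^n)=\phi(a^nb^n)=n\phi(a)+n\phi(b)+O(1).$$
This is a contradiction.
\end{proof}

\begin{proposition}
$E$ is automatic.
\end{proposition}

\begin{proof}
We begin with a normal form for $G$. Rewrite words by free cancellation and by replacing the left side of any reading (\ref{square}) by its right side, with $z=1$. The process terminates, since each step either shortens the word or moves a horizontal letter to the left. Apart from those of free cancellation, the only overlaps have the form $\xi^{-1}\xi\tau$ or $\xi\tau\tau^{-1}$. They are resolved by the second and third readings of the same square. So the irreducible words form a regular language $\cN$ that evaluates bijectively onto $G$.

Let $w\in\cN$. Right multiplication by a vertical letter adds or removes a final letter. For a horizontal letter $\tau$, write $w=w_0f$, where $f$ is the longest vertical suffix across which $\tau$ can be moved. Say $f\tau=\tau'f'$ in $G$. The word $f'$ has the same length as $f$, and it is reduced because left sides determine readings.

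If $w_0$ does not end in $\tau'^{-1}$, then the normal form of $w\tau$ is $w_0\tau'f'$. If $w_0=w_1\tau'^{-1}$, then it is $w_1f'$. Indeed, a cancellation between $w_1$ and $f'$ would make $w_1\tau'^{-1}$ reducible, by the fourth reading of the first square. This second case is the first with the two words interchanged. So the normal forms of adjacent elements either differ by a final letter or form a pair
\begin{equation}\label{pair}
w_0f,\qquad w_0\tau'f',
\end{equation}
in which $f$ and $f'$ are the two sides of a strip of squares from one family.

We lift $\cN$ to $E$ in a way that varies over the Bass--Serre tree, in the spirit of \cite{NS}. Let $S$ consist of the three homomorphisms $\chi\colon F\to\Z$ that ignore subscripts and have
$$(\chi(a),\chi(b))=(0,0),\ (1,0)\ \text{or}\ (0,1).$$
For each $u\in\{a,b,ab\}$, the set of values $\chi(u)$ with $\chi\in S$ is exactly $\{0,1\}$. So for $\chi\in S$ and a horizontal letter $\tau$ we can choose $\chi^\tau\in S$ as follows. If $\tau$ or $\tau^{-1}$ belongs to the inverting rule for $u$, require
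$$\chi(u)+\chi^\tau(u)=1.$$
Otherwise put $\chi^\tau=\chi$.

Read a word of $\cN$ from left to right, carrying a state $\chi\in S$ which is initially $0$. Replace each vertical letter $\xi$ by the letter $\xi z^{-\chi(\xi)}$. Leave each horizontal letter $\tau$ as it is, and change the state to $\chi^\tau$. The result is a regular language $\cN'$ that evaluates bijectively onto the image of a section.

We claim that the lifts of a pair (\ref{pair}) synchronously fellow-travel in $E$. They agree along $w_0$. Let $\chi$ be the state after $w_0$, and put $\chi'=\chi^{\tau'}$. Let $g,g'$ be initial segments of $f,f'$ of equal length. Then $g\tau''=\tau'g'z^k$ in $E$ for some horizontal letter $\tau''$ and some $k$, and so
$$gz^{-\chi(g)}\,\tau''=\tau'\,g'z^{-\chi'(g')}\,z^{k-\chi(g)+\chi'(g')}.$$
We must bound the last exponent.

For the families of $q$, $q'$, the $r_j$ and the first rule, we have $k=0$ and $\chi'=\chi$. In these cases $g$ and $g'$ have the same exponent sum in each colour, apart from a possible incomplete block $(a_1b_1)^{\pm1}$ or $(b_1a_1)^{\pm1}$ at each end. So the exponent is bounded.

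For an inverting rule, both $t^{-1}u_1t$ and $tu_1t^{-1}$ equal $u_1^{-1}z$. Apart from boundedly many squares at the ends of the strip, we therefore have $g=u_1^n$, $g'=u_1^{-n}$ and $k=n$ for some $n\in\Z$. The exponent is then $n(1-\chi(u)-\chi'(u))+O(1)=O(1)$. This proves the claim.

Thus words of $\cN'$ over adjacent elements of $G$ synchronously fellow-travel in $E$, and their lengths differ by one. The language $\cN'(\{z\}^*\cup\{z^{-1}\}^*)$ is regular and evaluates bijectively onto $E$. If two of its words have adjacent values, then their $\cN'$ parts fellow-travel, so their final powers of $z$ differ by a bounded amount. The whole words therefore fellow-travel, and this language is an automatic structure.
\end{proof}

\begin{remark}
The section given by $\cN'$ has $\sigma(G,g)$ finite for all $g$, so the class of $E$ is weakly bounded by \cite[Theorem 4.1]{NR2}. It is not bounded, since a bounded cocycle would also give a quasimorphism satisfying Lemma \ref{qm}(1), and that is all Proposition \ref{notbi} uses. Whether such classes exist was asked in \cite{NR2}. The first example is due to Frigerio and Sisto \cite{FS}, and the first on a finitely presented group to Ascari and Milizia \cite{AM}.
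\end{remark}

\section{Bounded Cocycles}

In view of the last remark, one might hope that a bounded central extension of a biautomatic group is always biautomatic. This also fails.

\begin{theorem}\label{bdd}
There is a central extension $0\to\Z\to E\to G\to1$, with $G$ the fundamental group of a compact nonpositively curved square complex, which is given by a bounded cocycle and is not biautomatic.
\end{theorem}

\begin{proof}
Use the construction of Section 3 with $\cC=\{a,b,c,\#\}$ and the rules
\begin{gather*}
(cx,\,xc,\,\cC,\,0)\quad\text{for }x=a,b,\#,\qquad(ab,\,cc,\,\cC,\,0),\\
(aa,\,ac,\,\{a,c,\#\},\,0),\qquad(\#a\#,\,\#c\#,\,\cC,\,1).
\end{gather*}

Suppose $E$ is biautomatic, take $\phi$ and $N$ from Lemma \ref{qm}, and put
$$W_n=\#\,a^{nN}b^N\,\#\,c^{(4-n)N}\qquad(n=1,2,3).$$
Using the rules with $m=0$, cancel all the $b$'s against $a$'s, reduce any remaining $a$'s to a single one, and move the $c$'s as needed. This turns $W_1$ into $\#c\#c^{5N-1}$, and both $W_2$ and $W_3$ into $\#a\#c^{5N-1}$. By (\ref{rewrite}),
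$$\phi(W_3)=\phi(W_2)=\phi(W_1)+1.$$
But $\phi(W_n)$ is affine in $n$ by Lemma \ref{qm}(2). So $E$ is not biautomatic.

To prove boundedness we use a counting quasimorphism in the style of Brooks \cite{Br}. Call a positive word in $F$ \emph{marked} if its colours are $\#w\#$, where $w$ is a word in $a,b,c$ with more $a$'s than $b$'s. Count the marked subwords of a reduced word $f$, and subtract the number in $f^{-1}$. Cutting a word destroys at most one marked subword, so this is a quasimorphism. Its homogenisation $\psi$ is the same count, per period, in the bi-infinite repetition of a cyclically reduced word. Extend $\psi$ to $F\times\langle z\rangle$ by $\psi(fz^k)=\psi(f)+k$, and let $D>0$ bound its defect.

The isomorphisms that define the HNN extension $E$ preserve $\psi$. Those of $q$, $q'$ and the $r_j$ preserve the colours and signs of cyclically reduced words. The isomorphism of a rule replaces copies of $u_1^{\pm1}$ by $(v_1z^m)^{\pm1}$, without changing the pattern of signs. The rules in the first line do not change the excess of $a$'s over $b$'s between consecutive $\#$'s of a maximal positive subword. The rule for $aa$ applies only to words without $b$, and it preserves the presence of an $a$ between two $\#$'s. Each use of the last rule destroys one marked subword and creates one $z$, or does the same for their inverses.

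We now use the standard method of cutting surfaces in a graph of groups (see \cite{CH}). Suppose $z^n$ is a product of $g\ge1$ commutators in $E$. Map a surface of genus $g$ with one boundary component to a graph of aspherical spaces for $E$, sending the boundary to $z^n$ in the vertex space. Make the map transverse to the edge spaces, remove preimage curves that bound discs, and cut along the others.

Each piece has Euler characteristic $-k\le0$, and its fundamental group maps to $F\times\langle z\rangle$. So the sum of $\psi$ over its oriented boundary curves has absolute value at most $kD$. By the invariance just proved, the two contributions of each cutting curve cancel. Hence $|n|\le(2g-1)D$.

Thus either $z$ has infinite order in the abelianisation of $E$, or it has positive stable commutator length. In the first case a homomorphism, and in the second Bavard's duality theorem \cite{Ba}, gives a homogeneous quasimorphism $\Psi$ on $E$ with $\Psi(z)=1$. Since $z$ is central, $\Psi(ez)=\Psi(e)+1$ for all $e$. So each fibre has exactly one element with $0\le\Psi<1$, and these elements form a section with bounded cocycle.
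\end{proof}

We leave open whether the class of a biautomatic central extension must be bounded, and whether a central extension of a biautomatic group that is both automatic and bounded must be biautomatic.

\end{document}
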